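\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newenvironment{proof}{\noindent{\bf Proof.}\ }{\hfill$\square$\medskip\par}
\newcommand{\MM}{\mathfrak{M}}

\title{\bf Sums of seven smooth cubes and large values of Weyl sums}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
By a theorem of Linnik, every large integer $n$ is a sum of seven positive cubes. When the cubes are required to have only small prime factors, Harcos needed nine of them, and Br\"udern and Wooley, followed by Drappeau and Shao, needed eight. We show that seven suffice, even if all prime factors must be at most $(\log n)^C$, where $C$ is an absolute constant. The proof rests on a bound with the optimal exponent for the seventh moment of cubic smooth Weyl sums.
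\end{abstract}

\section{Introduction}

The representation of integers as sums of cubes is one of the oldest testing grounds of additive number theory. Four positive cubes are expected to suffice for every large integer, but the best known result is still that of Linnik \cite{Lin}, who showed in 1943 that seven are enough. His proof depends on ternary quadratic forms. Much later, Vaughan \cite{Vcubes} used the circle method to prove that the equation
\begin{equation}\label{seven}
n=x_1^3+\dots+x_7^3
\end{equation}
has $\gg n^{4/3}$ solutions in positive integers. Smooth numbers, that is, integers without large prime factors, are an essential tool in this work. However, some of the variables have to be kept free of this restriction, in order that Weyl differencing may be applied to them.

One may ask whether all the variables can be taken smooth, as Balog and S\'ark\"ozy \cite{BS} did for linear equations. Harcos \cite{Harcos} proved that every large $n$ is a sum of nine cubes with no prime factor exceeding $\exp(c\sqrt{\log n\log\log n})$. Br\"udern and Wooley \cite{BW} reduced the number of cubes to eight. Building on work of Harper \cite{Harper}, Drappeau and Shao \cite{DS} then lowered the bound on the prime factors to a power of $\log n$, again with eight cubes. There has been striking recent progress on Waring's problem in large degree, see \cite{CD}. To our knowledge, the case of seven smooth cubes has remained open, even when prime factors up to $n^{\varepsilon}$ are allowed. We settle it here.

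\begin{theorem}\label{mainth}
For every $\varepsilon>0$ there exists $C>0$ such that, for all sufficiently large $n$, the equation (\ref{seven}) has at least $n^{4/3-\varepsilon}$ solutions in positive integers having no prime factor larger than $(\log n)^C$.
\end{theorem}

The number of cubes cannot be reduced without improving Linnik's theorem. The bound on the prime factors is best possible apart from the value of $C$, see Section \ref{open}.

Theorem \ref{mainth} is deduced from an estimate for the seventh moment of smooth Weyl sums, Theorem \ref{moment} below. We treat separately each set on which the sum has a given size, and perform an efficient differencing with a modulus adapted to that size. The differenced sum carries irregular weights, so that Weyl's inequality does not apply to it. We pair it with a shorter Weyl sum so as to form an energy, that is, the number of solutions of an equation. In this count the weights can be dropped.

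Section \ref{Def} fixes the notation and states the moment estimate. Section \ref{red} reduces it to the energy, which is bounded in Section \ref{energy}, and Section \ref{proofmoment} completes its proof. In Section \ref{good} we construct a convenient set of smooth numbers, from which Theorem \ref{mainth} follows in Section \ref{proofmain}. Some remaining problems are collected in Section \ref{open}.

\section{Definitions and previous results}\label{Def}

We write $e(\alpha)=e^{2\pi i\alpha}$, denote by $\|\alpha\|$ the distance from $\alpha$ to the nearest integer, and by $\tau$ the divisor function. Variables of summation are positive integers, and integrals are over $\mathbb{R}/\mathbb{Z}$, unless otherwise indicated.

Let $\mathcal{C}(R)$ be the set of completely multiplicative functions $c$ such that $|c|\le1$ and $c(p)=0$ for all primes $p>R$. We put
$$f_c(\alpha;P)=\sum_{x\le P}c(x)e(\alpha x^3).$$
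The usual smooth Weyl sum corresponds to the choice $c(p)=1$ for $p\le R$. The major arcs are the sets
$$\MM(Z,P)=\left\{\alpha\in\mathbb{R}/\mathbb{Z}:\ \|q\alpha\|\le ZP^{-3}\text{ for some }1\le q\le Z\right\}.$$

For the usual sum, with $R$ a small power of $P$, one expects the $s$-th moment to be $O(P^{s-3+\varepsilon})$ for all $s\ge6$. Vaughan \cite{Vnew} studied the even moments by efficient differencing, and Wooley \cite{Wbreak} extended the method to all real exponents. The expected bound was proved for $s\ge7.691$ in \cite{BW} and for $s\ge7.5906$ in \cite{Wthree}. We reach $s=7$, with a power saving on the minor arcs.

\begin{theorem}\label{moment}
(i) For every $\varepsilon>0$ there exists $\eta>0$ such that, uniformly for $c\in\mathcal{C}(N^\eta)$,
$$\int|f_c(\alpha;N)|^7\,d\alpha\ll N^{4+\var{}epsilon}.$$
(ii) For every $0<\sigma\le1$ there exist $\eta,\delta>0$ such that, uniformly for $c\in\mathcal{C}(N^\eta)$,
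$$\int_{\alpha\notin\MM(N^\sigma,N)}|f_c(\alpha;N)|^7\,d\alpha\ll N^{4-\delta}.$$
\end{theorem}

The factorization and the differencing of Section \ref{red}, and the splitting of the differenced sum in Section \ref{energy}, are taken from \cite{Vnew,Wbreak}. Dissections according to the size of a smooth Weyl sum have been used by Br\"udern and Wooley, see for instance \cite{BWpart}.

We shall need two classical inequalities. The first \cite[Lemma 2.2]{Vbook} states that, if $X,Y\ge1$, $(a,q)=1$ and $|\alpha-a/q|\le q^{-2}$, then
\begin{equation}\label{minsum}
\sum_{l\le X}\min\left(Y,\|\alpha l\|^{-1}\right)\ll\left(XY/q+X+q\right)\log(2Xq).
\end{equation}
The second is the double large sieve of Bombieri and Iwaniec \cite[Lemma 2.4]{BI}.

\begin{lemma}\label{dls}
Let $({\bf x}_u)$ and $({\bf y}_v)$ be finite families in $\mathbb{R}^2$ with $|x_{u,i}|\le X_i$ and $|y_{v,i}|\le Y_i$ for $i=1,2$. Then
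$$\Big|\sum_{u,v}e({\bf x}_u\cdot{\bf y}_v)\Big|^2\ll(1+X_1Y_1)(1+X_2Y_2)\,\mathcal{N}_1\mathcal{N}_2.$$
Here $\mathcal{N}_1$ counts the pairs $(u,u')$ with $|x_{u,i}-x_{u',i}|\le1/(2Y_i)$ for $i=1,2$, and $\mathcal{N}_2$ counts the pairs $(v,v')$ with $|y_{v,i}-y_{v',i}|\le1/(2X_i)$ for $i=1,2$.
\end{lemma}

In Sections \ref{red} to \ref{proofmoment}, we fix $0<\eta<1$, take $N$ large in terms of $\eta$, and set $R=N^\eta$. The notation $A\lesssim B$ means that $A\le R^{C}B$ for some absolute constant $C$. In particular, $\log N\lesssim1$ and $\tau(l)\lesssim1$ for $l\le N^{20}$.

For $0<P\le N$ and $T>0$, define
$$I(P,T)=\sup_{c\in\mathcal{C}(R)}\int_{|f_c(\alpha;P)|\ge T}|f_c(\alpha;P)|^4\,d\alpha,\qquad J(P,T)=\frac{T^3}{P^4}\,I(P,T).$$
Both quantities vanish if $T>P$ or $P<1$. The equation $x_1^3-x_2^3=x_3^3-x_4^3$ has $\lesssim P^2$ solutions with $x_i\le P$, by the divisor bound. Hence
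\begin{equation}\label{hua}
J(P,T)\lesssim\frac{T}{P}\cdot\frac{T^2}{P}.
\end{equation}
We have to show that $J(P,T)\lesssim1$ in all cases, and to save a power when $T$ is much smaller than $P$.

\section{Reduction of the problem to an energy}\label{red}

For $M\ge1$ and $M^3\le P\le N$, let $\mathcal{E}(P,M)$ be the number of solutions of
\begin{equation}\label{eqenergy}
k_1(3s_1^2+k_1^2m_1^6)-k_2(3s_2^2+k_2^2m_2^6)=4(y_1^3-y_2^3)
\end{equation}
in positive integers with $k_i\le P/M^3$, $s_i\le2P$, $m_i\le MR$ and $y_i\le P/M$. This section is devoted to the following inequality.

\begin{lemma}\label{reduction}
Suppose that $T\le P\le N$, $R\le W\le M\le T/W$ and $M^3\le P$. Put
$$Q=P/M,\qquad T'=T/(MR^4),\qquad \Phi=I(Q,T')/T'^2.$$
Then
$$I(P,T)\lesssim\sum_{d>W}I(P/d,T/R)+PM^2\Phi+M\Phi^{1/2}\sum_{d\le W}\mathcal{E}(P/d,M/d)^{1/2}.$$
\end{lemma}

We fix $c\in\mathcal{C}(R)$ and abbreviate $f(\alpha)=f_c(\alpha;P)$.

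\subsection{Factorization of the variable}

\begin{lemma}\label{factor}
Let $1\le M\le P\le N$. There is a probability measure $\nu$ on the sums $h=f_{c'}(\cdot\,;P/M)$, with $c'\in\mathcal{C}(R)$, such that for all $\alpha$
$$|f(\alpha)|\le M+R^2\int\sum_{M<m\le MR}|h(m^3\alpha)|\,d\nu(h).$$
\end{lemma}

\begin{proof}
Let $x>M$ with $c(x)\ne0$. Multiply the prime factors of $x$ in decreasing order until the product exceeds $M$. This gives the unique factorization $x=my$ such that, if $p$ is the least prime factor of $m$, then $M<m\le Mp$ and $y$ has no prime factor larger than $p$. Note that $p\le R$.

To separate the variables, let $\omega$ be the even function on $\mathbb{R}$ which equals $1$ on $[0,\log\lfloor P\rfloor]$, vanishes beyond $\log(\lfloor P\rfloor+1)$, and is linear in between. We have $\int_{\mathbb{R}}|\widehat\omega|\ll\log2P$, and the indicator function of $my\le P$ is
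$$\int_{\mathbb{R}}\widehat\omega(t)(my)^{2\pi it}\,dt.$$
For given $p$ and $t$, the coefficient of $y\le P/M$ is now $c(y)y^{2\pi it}$, restricted to the integers with no prime factor larger than $p$. This function belongs to $\mathcal{C}(R)$. The pairs $(p,t)$ have total mass $O(R\log N)$, and the lemma follows from the triangle inequality.
\end{proof}

We return to the hypotheses of Lemma \ref{reduction}. Let $\phi_h$ equal $|h|^2$ where $|h|\ge T'$, and $0$ elsewhere. Then
\begin{equation}\label{phi}
\int\phi_h\le\Phi.
\end{equation}
In Lemma \ref{factor}, the term $M$ and the terms with $|h(m^3\alpha)|<T'$ contribute at most $T/W+T/R\le T/2$. Thus, when $|f(\alpha)|\ge T$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{majorant}
|f(\alpha)|^2\lesssim M\int\sum_{M<m\le MR}\phi_h(m^3\alpha)\,d\nu(h).
\end{equation}

\subsection{Removal of large common divisors}

We split the set where $|f|\ge T$ into two parts. The part $E_1$ consists of those $\alpha$ for which
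$$|f_c(d^3\alpha;P/d)|\ge|f(\alpha)|/R\quad\text{for some }d>W,$$
and $E_2$ is the rest. Multiplication by $d^3$ preserves the measure on $\mathbb{R}/\mathbb{Z}$, so that
\begin{equation}\label{E1}
\int_{E_1}|f|^4\le R^4\sum_{d>W}I(P/d,T/R).
\end{equation}

For $d\mid m$, let $f_{d,m}$ be the part of $f$ coming from the integers $x$ with $(x,m)=d$. By M\"obius inversion,
$$f_{d,m}(\alpha)=\sum_{l\mid m/d}\mu(l)c(dl)f_c\big((dl)^3\alpha;P/dl\big).$$
If $\alpha\in E_2$ and $m\le MR$, the sum of $|f_{d,m}(\alpha)|$ over $d>W$ is therefore at most $\tau(m)^2|f(\alpha)|/R\le|f(\alpha)|/2$. It follows that
$$|f(\alpha)|^2\lesssim\sum_{d\mid m,\ d\le W}|f_{d,m}(\alpha)|^2.$$
Combining this with (\ref{majorant}), we find a sum $h$ such that
\begin{equation}\label{E2}
\int_{E_2}|f|^4\lesssim M\sum_{d\le W}\ \sum_{M/d<m\le MR/d}\int|f_{d,dm}(\alpha)|^2\phi_h(d^3m^3\alpha)\,d\alpha.
\end{equation}

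\subsection{Efficient differencing}

We have
$$f_{d,dm}(\alpha)=c(d)\sum_{x\le P/d,\ (x,m)=1}c(x)e(\alpha d^3x^3).$$
Split this sum according to the class of $x^3$ modulo $m^3$. The function $\phi_h(d^3m^3\alpha)$ has period $(dm)^{-3}$, so distinct classes are orthogonal in the integral in (\ref{E2}). Since $(x,m)=1$, each class of $x^3$ comes from $\lesssim1$ classes of $x$ modulo $m^3$. By the Cauchy--Schwarz inequality and the positivity of $\phi_h$, the integral is
$$\lesssim\int\phi_h(\beta)\sum_{\substack{x,x'\le P/d,\ (xx',m)=1\\ x\equiv x'\bmod m^3}}c(x)\overline{c(x')}\,e\Big(\beta\,\frac{x^3-x'^3}{m^3}\Big)\,d\beta.$$
These expressions are nonnegative, and we sum them over $m$. Denote by $F_d(\beta)$ the total contribution of the terms with $x>x'$ to the resulting trigonometric polynomial. In view of (\ref{phi}), the sum over $m$ in (\ref{E2}) is
\begin{equation}\label{diag}
\lesssim\frac{PM}{d^2}\,\Phi+\int|F_d|\phi_h\le\frac{PM}{d^2}\,\Phi+\Phi^{1/2}\Big(\int|F_d|^2|h|^2\Big)^{1/2}.
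\end{equation}

Write $x-x'=km^3$ and $x+x'=s$. Then $k\le(P/d)/(M/d)^3$, $s\le2P/d$, and
$$4(x^3-x'^3)/m^3=k(3s^2+k^2m^6).$$
All the weights have modulus at most $1$, so orthogonality gives
$$\int|F_d|^2|h|^2\le\mathcal{E}(P/d,M/d).$$
Lemma \ref{reduction} now follows from (\ref{E1}), (\ref{E2}) and (\ref{diag}).

\section{Estimate of the energy}\label{energy}

\begin{lemma}\label{energybound}
Let $M\ge1$ and $M^3\le P\le N$. With $Q=P/M$ and $H=P/M^3$, we have
$$\mathcal{E}(P,M)\lesssim Q^3H^{1/2}.$$
\end{lemma}

The relations $PHM=Q^2$, $P^2H=Q^3$ and $HM^2=Q$ will be used repeatedly. We have $\mathcal{E}(P,M)=\int|G|^2|u|^2$, where
$$G(\alpha)=\sum_{k\le H}\sum_{s\le2P}\sum_{m\le MR}e\big(\alpha k(3s^2+k^2m^6)\big),\qquad u(\alpha)=\sum_{y\le Q}e(4\alpha y^3).$$
A given value $l=k(3s^2+(km^3)^2)$ arises from $\lesssim1$ triples. Indeed, $k$ divides $l$, and $l/k$ has $O(\tau(l))$ representations by the form $3X^2+Y^2$. Together with the count used in (\ref{hua}), this gives
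\begin{equation}\label{L2}
\int|G|^2\lesssim Q^2,\qquad\int|u|^4\lesssim Q^2.
\end{equation}
By the Cauchy--Schwarz inequality, $|G|^2\le AB$, where
$$A(\alpha)=\sum_{k\le H}\Big|\sum_{s\le2P}e(3\alpha ks^2)\Big|^2,\qquad B(\alpha)=\sum_{k\le H}\Big|\sum_{m\le MR}e(\alpha k^3m^6)\Big|^2.$$

\subsection{The quadratic sum}

The following estimate is essentially contained in \cite[Section 3]{Vnew}.

\begin{lemma}\label{quadratic}
If $0<Z\le P$ and $\alpha\notin\MM(Z,Q)$, then $A(\alpha)\lesssim Q^3/Z$.
\end{lemma}

\begin{proof}
Expanding the square and using the divisor bound, we get
$$A(\alpha)\lesssim PH+\sum_{l\le12PH}\min\left(P,\|\alpha l\|^{-1}\right).$$
Choose coprime $a,q$ with $q\le PH$ and $\lambda:=|q\alpha-a|\le1/(PH)$. Then (\ref{minsum}) gives $A(\alpha)\lesssim PH+Q^3/q$.

Suppose that $Q^3\lambda>q$. Choose coprime $a_1,q_1$ with $q_1\le2/\lambda$ and $|q_1\alpha-a_1|\le\lambda/2$. The fractions $a/q$ and $a_1/q_1$ are distinct, so that $1\le q\lambda/2+q_1\lambda$ and $q_1\ge1/(2\lambda)\ge PH/2$. Applying (\ref{minsum}) with $q_1$, we get $A(\alpha)\lesssim PH+1/\lambda$.

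In both cases,
$$A(\alpha)\lesssim PH+Q^3/\max(q,Q^3\lambda).$$
The maximum exceeds $Z$ by hypothesis, and $PH=Q^3/P\le Q^3/Z$.
\end{proof}

\subsection{Contribution of the minor arcs}

Let $\mathfrak{n}$ be the complement of $\MM(P,Q)$. On this set we have $A\lesssim PH$. Write $B=B_0+B_1$, where $B_0\le HMR$ is the constant term. The integral $\int|B_1|^2$ counts the solutions of
$$k_1^3(m_1^6-m_2^6)=k_2^3(m_3^6-m_4^6)\ne0.$$
This is a multiplicative energy. Once the left-hand side is fixed, both $k_2$ and $m_3-m_4$ are among its divisors, and they determine $m_3$ and $m_4$. Hence $\int|B_1|^2\lesssim HM^2$.

Put $\Sigma=\int_{\mathfrak{n}}|G|^4$. Using (\ref{L2}), we obtain
$$\Sigma\lesssim PH\int_{\mathfrak{n}}|G|^2(HM+|B_1|)\lesssim HQ^4+H^{1/2}Q^2\Sigma^{1/2}.$$
Thus $\Sigma\lesssim HQ^4$, and
\begin{equation}\label{minorenergy}
\int_{\mathfrak{n}}|G|^2|u|^2\le\Sigma^{1/2}\Big(\int|u|^4\Big)^{1/2}\lesssim Q^3H^{1/2}.
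\end{equation}

\subsection{Contribution of the major arcs}

We apply Br\"udern's pruning argument \cite{Bru} to the nonnegative function
$$\Psi(\alpha)=B(\alpha)|u(\alpha)|^2=\sum_{l\in\mathbb{Z}}\psi_le(l\alpha).$$
Its coefficients are nonnegative, with sum $\lesssim HM^2Q^2=Q^3$. The coefficient $\psi_0$ counts the solutions of $k^3(m_1^6-m_2^6)=4(y_1^3-y_2^3)$. Separating the case $m_1=m_2$, we find
$$\psi_0\lesssim HMQ+HM^2\lesssim Q^3/P.$$

Let $1\le Z\le P$. A multiple of a Fej\'er kernel provides a trigonometric polynomial $\kappa\ge0$, with coefficients $O(Z/Q^3)$, such that $\kappa(\theta)\ge1$ for $\|\theta\|\le Z/Q^3$. Therefore
$$\int_{\MM(Z,Q)}\Psi\le\sum_{q\le Z}\int\kappa(q\alpha)\Psi(\alpha)\,d\alpha\ll\frac{Z}{Q^3}\Big(Z\psi_0+\sum_{l\ne0}\tau(|l|)\psi_l\Big)\lesssim Z.$$
By Lemma \ref{quadratic}, the integral of $|G|^2|u|^2\le A\Psi$ over $\MM(Z,Q)\setminus\MM(Z/2,Q)$ is $\lesssim Q^3$. These sets cover $\MM(P,Q)$ as $Z$ runs over the numbers $2^{-i}P\ge1$ with $i\ge0$. Together with (\ref{minorenergy}), this proves Lemma \ref{energybound}.

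\section{Proof of Theorem \ref{moment}}\label{proofmoment}

\subsection{The recurrence}

Suppose that $T\le P\le N$, $W\ge R$ and $T^2/P\ge W^4$. We adapt $M$ to the level $T$ by setting
$$M^3=\frac{T^2}{PW}.$$
Then $W\le M\le M^3\le T/W$, so that Lemma \ref{reduction} applies. Put $J'=J(Q,T')$. We have $\Phi\lesssim J'P^4M/T^5$, while Lemma \ref{energybound} gives
$$\sum_{d\le W}\mathcal{E}(P/d,M/d)^{1/2}\lesssim Q^{3/2}\sum_{d\le W}\Big(\frac{Pd^2}{M^3}\Big)^{1/4}\le Q^{3/2}(P/T)^{1/2}W^{7/4}.$$
Multiplying the inequality of Lemma \ref{reduction} by $T^3/P^4$, we arrive at
\begin{equation}\label{rec}
J(P,T)\lesssim\sum_{d>W}d^{-4}J(P/d,T/R)+W^{-1}J'+W^2J'^{1/2}.
\end{equation}

Let $\Lambda$ be the supremum of $J(P,T)$ over $P\le N$ and $T>0$. Trivially $\Lambda\le N^3$. We use (\ref{hua}) when $T^2/P<W^4$, and (\ref{rec}) otherwise. This gives an absolute constant $C_0>0$ such that, for every $W\ge R$,
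$$\Lambda\le R^{C_0}\left(W^4+W^{-1}\Lambda+W^2\Lambda^{1/2}\right).$$
Taking $W=R^{C_0+1}$, we deduce that $\Lambda\lesssim1$. A dyadic decomposition now yields
\begin{equation}\label{seventh}
\int|f_c(\alpha;P)|^7\,d\alpha\le1+8\sum_{T=2^i\le P,\ i\ge0}T^3I(P,T)\lesssim P^4\qquad(1\le P\le N).
\end{equation}
This proves part (i).

\subsection{A power saving}

\begin{lemma}\label{saving}
Let $\sigma>0$. There exists $\delta>0$ such that, if $\eta$ is small enough, then $J(P,T)\le N^{-\delta}$ whenever $P\le N$ and $T\le PN^{-\sigma}$.
\end{lemma}

\begin{proof}
Put $\lambda_j=(4/3)^j\sigma/2$ and $\delta_j=12^{-j}\sigma/3$. We show by induction on $j\ge0$ that, for $\eta$ small in terms of $j$ and $\sigma$, the conditions $T/P\le N^{-\sigma}$ and $T^2/P\le N^{\lambda_j}$ imply $J(P,T)\le N^{-\delta_j}$. For $j=0$ this follows from (\ref{hua}).

To pass from $j$ to $j+1$, we may assume that $N^{\lambda_j}<T^2/P\le N^{\lambda_{j+1}}$. Take $W=N^{\delta_j/6}$. As $\delta_j\le\lambda_j$, we have $T^2/P\ge W^4$. Moreover, $T'/Q\le T/P$ and
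$$T'^2/Q\le(T^2/P)^{2/3}W^{1/3}\le N^{8\lambda_j/9+\lambda_j/18}\le N^{\lambda_j}.$$
The induction hypothesis gives $J'\le W^{-6}$. Since $\Lambda\lesssim1$, the inequality (\ref{rec}) shows that $J(P,T)\lesssim W^{-1}=N^{-2\delta_{j+1}}$, which completes the induction.

We always have $T^2/P\le N$, so it suffices to take $j$ with $\lambda_j\ge1$.
\end{proof}

\subsection{Location of the largest values}

We pass from a moment to a pointwise bound by a spacing argument going back to Vinogradov.

\begin{lemma}\label{weyl}
Let $0<\sigma\le1/31$ and let $\eta$ be small enough. If $c\in\mathcal{C}(R)$ and $|f_c(\alpha;N)|\ge N^{1-\sigma}$, then $\alpha\in\MM(N^{31\sigma},N)$.
\end{lemma}

\begin{proof}
Take $M=N^{10\sigma}$ and $Q=N/M$. By Lemma \ref{factor}, there is a sum $h=f_{c'}(\cdot\,;Q)$ with
$$\sum_{M<m\le MR}|h(m^3\alpha)|\ge N^{1-\sigma}/(2R^2).$$
Since $|h|\le Q$, there are $\gtrsim MN^{-\sigma}$ values of $m$ for which $|h(m^3\alpha)|\ge V:=QN^{-\sigma}R^{-4}$. The derivative of $h$ is bounded by $2\pi Q^4$. Hence $|h|\ge V/2$ within a distance $V/(4\pi Q^4)$ of each corresponding point $m^3\alpha$.

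If these points were $Q^{-3}$-separated modulo $1$, we would have
$$\int|h|^7\gtrsim MN^{-\sigma}V^8Q^{-4}\gtrsim N^{\sigma}Q^4,$$
contradicting (\ref{seventh}). Thus $\|q\alpha\|<Q^{-3}=N^{30\sigma-3}$ for some $q=m^3-m'^3$ with $1\le q\le(MR)^3\le N^{31\sigma}$.
\end{proof}

Apply Lemmas \ref{saving} and \ref{weyl} with $\sigma/31$ in place of $\sigma$. Outside $\MM(N^\sigma,N)$, only the levels $T\le N^{1-\sigma/31}$ occur in the decomposition (\ref{seventh}), and each of them contributes $O(N^{4-\delta})$. After halving $\delta$, we obtain part (ii).

\section{A good set of smooth numbers}\label{good}

\subsection{Construction}

Let $n$ be large, and put $P=n^{1/3}$ and $\ell=\lceil\log n\rceil$. Fix $0<\rho\le1/210$ and set $y=\ell^{3/\rho}$. From now on, implied constants may depend on $\rho$.

Divide $(y,2y]$ into $\ell$ equal intervals. By the prime number theorem, one of them contains at least $y/(2\ell\log y)$ primes. Call its left endpoint $z$, and let $t\le\ell$ be the integer for which
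$$X:=Pz^{-t}\in[z,z^2).$$
We can find disjoint sets of primes $\mathcal{P}_1,\dots,\mathcal{P}_t$ in $(z,z(1+1/\ell)]$, each of cardinality at least $z^{1-\rho}$. A product of $j\le t$ of these primes lies in $[z^j,3z^j]$.

Let $\mathcal{B}$ be the set of products $p_1\cdots p_t$ with $p_i\in\mathcal{P}_i$, so that $|\mathcal{B}|\ge z^{(1-\rho)t}$. We define
$$g(\alpha)=\frac1{|\mathcal{B}|}\sum_{b\in\mathcal{B}}e(\alpha b^3),\qquad S(\alpha)=\frac1X\sum_{x\le X}g(x^3\alpha).$$
The integers $xb$ occurring in $S$ have no prime factor larger than $z^2\le(\log n)^{7/\rho}$.

\subsection{The minor arcs}

\begin{lemma}\label{minorS}
If $\rho$ is small enough, then
$$\int_{\alpha\notin\MM(P^{1/20},P)}|S(\alpha)|^7\,d\alpha=o(1/n).$$
\end{lemma}

\begin{proof}
Put $N=3z^t$. For $\theta\in[0,1]^t$, let $c_\theta$ be the completely multiplicative function which equals $e(\theta_i)$ on $\mathcal{P}_i$ and vanishes at all other primes. Then
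$$|\mathcal{B}|\,g(\alpha)=\int_{[0,1]^t}f_{c_\theta}(\alpha;N)e(-\theta_1-\dots-\theta_t)\,d\theta.$$
We apply H\"older's inequality and Theorem \ref{moment}(ii) with $\sigma=1/30$. For an absolute $\delta>0$, this gives
$$\int_{\alpha\notin\MM(N^{1/30},N)}|g(\alpha)|^7\,d\alpha\ll N^{-3-\delta+7\rho}.$$
The right-hand side is $o(1/n)$ when $7\rho<\delta$, since $N=P^{1-o(1)}$.

If $x\le X$ and $x^3\alpha\in\MM(N^{1/30},N)$, then $\alpha$ belongs to $\MM(X^3N^{1/30},P)$, which is contained in $\MM(P^{1/20},P)$. The lemma therefore follows from the inequality $|S(\alpha)|^7\le X^{-1}\sum_{x\le X}|g(x^3\alpha)|^7$ and a change of variable.
\end{proof}

\subsection{The major arcs}

For $(a,q)=1$ and real $\beta$, put
$$\gamma(q,a)=\frac1q\sum_{r=1}^qe(ar^3/q),\qquad\mathcal{V}(\beta)=\frac1{|\mathcal{B}|}\sum_{b\in\mathcal{B}}\frac1{bX}\int_0^{bX}e(\beta\xi^3)\,d\xi.$$
We have $\gamma(q,a)\ll q^{-1/3}$ by \cite[Theorem 4.2]{Vbook}. Since $P\le bX\le3P$, integration by parts gives $\mathcal{V}(\beta)\ll(1+n|\beta|)^{-1/3}$.

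\begin{lemma}\label{majorS}
Let $\alpha=a/q+\beta$ with $(a,q)=1$, and put $Z=q(1+n|\beta|)$.

(i) If $Z\le z^{3/4}$, then $S(\alpha)=\gamma(q,a)\mathcal{V}(\beta)+O(Z/z)$.

(ii) If $Z\le P^{1/10}$, then $S(\alpha)\ll Z^{-3/10}$.
\end{lemma}

\begin{proof}
In case (i), every $b\in\mathcal{B}$ is coprime to $q$, so that $\gamma(q,ab^3)=\gamma(q,a)$. We split the sum over $x$ into classes modulo $q$ and use partial summation. This gives the formula with an error $O(Z/X)$. It also gives (ii) for $Z\le z^{3/4}$.

Assume now that $z^{3/4}<Z\le P^{1/10}$. Let $j$ be the least integer with $U:=z^j\ge Z$. Then $U\le Z^3$ and $3j\le t$. As $q\le z^j$, at most $j$ of the sets $\mathcal{P}_i$ contain a divisor of $q$. Among the other sets choose two disjoint groups of $j$ sets, and let $\mathcal{U}_1,\mathcal{U}_2$ be the corresponding sets of products. They lie in $[U,3U]$, consist of integers coprime to $q$, and have at least $U^{1-\rho}$ elements each. Write $b=uvw$, where $u\in\mathcal{U}_1$, $v\in\mathcal{U}_2$, and $w$ is the product of the remaining primes.

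Fix $x$ and $w$. Let $a'/q'$ be the fraction $ax^3w^3/q$ in lowest terms, and put $\beta'=\beta x^3w^3$ and $\Theta=1+|\beta'|U^6$. Since $wU^2\asymp P/X$, we have
\begin{equation}\label{height}
Z\Big(\frac{x}{X(q,x)(q,w)}\Big)^3\ll q'\Theta\ll Z\le U.
\end{equation}
We apply Lemma \ref{dls} to
$${\bf x}_u=\big(\{a'u^3/q'\},\beta'u^3\big),\qquad{\bf y}_v=\big(q'\{v^3/q'\},v^3\big),$$
where $\{\cdot\}$ is the fractional part. We may take $X_1=1$, $Y_1=q'$, $X_2=27\Theta U^{-3}$ and $Y_2=27U^3$.

A pair counted by $\mathcal{N}_1$ satisfies $u^3\equiv u'^3\bmod q'$ and $|u-u'|\ll U/\Theta$. The same holds for the pairs counted by $\mathcal{N}_2$. A unit modulo $q'$ has $O(q^\rho)$ cube roots, so (\ref{height}) gives $\mathcal{N}_i\ll|\mathcal{U}_i|q^\rho U/(q'\Theta)$. Consequently,
$$\frac1{|\mathcal{U}_1||\mathcal{U}_2|}\Big|\sum_{u,v}e\big(\alpha(xuvw)^3\big)\Big|\ll\frac{(qU)^\rho}{(q'\Theta)^{1/2}}\le\frac{Z^{4\rho}}{(q'\Theta)^{1/3}}\ll Z^{4\rho-1/3}\,\frac{X(q,x)(q,w)}{x}.$$

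It remains to average the greatest common divisors. For $x$ we have
$$\sum_{x\le X}\frac{(q,x)}{x}\ll\tau(q)\log X\ll Z^\rho.$$
The mean value of $(q,w)$ is at most
$$\prod_{i=1}^t\Big(1+\sum_{p\in\mathcal{P}_i,\ p\mid q}\frac{p}{|\mathcal{P}_i|}\Big)\le\prod_{p\mid q,\ p>z}(1+2z^\rho)\le q^{2\rho}.$$
Hence $S(\alpha)\ll Z^{7\rho-1/3}\le Z^{-3/10}$.
\end{proof}

\section{Proof of Theorem \ref{mainth}}\label{proofmain}

Choose $\rho\le\varepsilon/3$ small enough for Section \ref{good} to apply. We shall prove that
\begin{equation}\label{goal}
\int S(\alpha)^7e(-n\alpha)\,d\alpha\gg1/n.
\end{equation}
Put $Y=z^{1/10}$. Let $\mathfrak{K}$ be the union of the disjoint arcs $|\alpha-a/q|\le Y/n$, where $1\le a\le q\le Y$ and $(a,q)=1$. It contains $\MM(Y,P)$.

For $Y\le Z\le2P^{1/20}$, the set $\MM(Z,P)\setminus\MM(Z/2,P)$ has measure $O(Z^2/n)$. On this set $S\ll Z^{-3/10}$, by Lemma \ref{majorS}(ii). Summing dyadically and using Lemma \ref{minorS}, we get
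$$\int_{\alpha\notin\mathfrak{K}}|S(\alpha)|^7\,d\alpha\ll Y^{-1/10}/n+o(1/n)=o(1/n).$$

On $\mathfrak{K}$ we insert Lemma \ref{majorS}(i), with a total error $O(Y^5/(zn))=o(1/n)$. The bounds for $\gamma$ and $\mathcal{V}$ allow us to complete the sum over $q$ and the integral over $\beta$. Thus the left-hand side of (\ref{goal}) equals $\mathfrak{S}(n)\mathfrak{J}(n)+o(1/n)$, where
$$\mathfrak{S}(n)=\sum_{q\ge1}\ \sum_{\substack{1\le a\le q\\(a,q)=1}}\gamma(q,a)^7e(-an/q),\qquad\mathfrak{J}(n)=\int_{\mathbb{R}}\mathcal{V}(\beta)^7e(-n\beta)\,d\beta.$$
The first factor is the usual singular series for seven cubes, which satisfies $\mathfrak{S}(n)\gg1$ by \cite[Theorem 4.6]{Vbook}. Since $n^{1/3}<bX\le3n^{1/3}$ for all $b\in\mathcal{B}$, Fourier inversion and Dirichlet's integral give
$$\mathfrak{J}(n)=\frac{\Gamma(4/3)^7}{\Gamma(7/3)}\,n^{4/3}\Big(\frac1{|\mathcal{B}|}\sum_{b\in\mathcal{B}}\frac1{bX}\Big)^7\gg\frac1n.$$
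This proves (\ref{goal}).

By orthogonality, the equation $n=\sum_{i=1}^7(x_ib_i)^3$ has
$$\gg(X|\mathcal{B}|)^7/n\ge n^{4/3-7\rho/3}$$
solutions with $x_i\le X$ and $b_i\in\mathcal{B}$. Each solution of (\ref{seven}) is obtained at most $X^7=n^{o(1)}$ times. The theorem follows with $C=7/\rho$.

\section{Open questions}\label{open}

For fixed $C\ge1$, there are $n^{(1-1/C)/3+o(1)}$ integers up to $n^{1/3}$ without a prime factor larger than $(\log n)^C$. The sums of seven of their cubes cannot cover $[n/2,n]$ unless $C\ge7/4$. The constant produced by our argument is much larger.

\begin{question}
What is the infimum of the constants $C$ for which every large $n$ is a sum of seven positive cubes with no prime factor exceeding $(\log n)^C$?
\end{question}

The exponent $7$ in Theorem \ref{moment} is dictated by the factor $H^{1/2}$ in Lemma \ref{energybound}. Both the diagonal solutions of (\ref{eqenergy}) and the major arcs contribute only $\lesssim Q^3$.

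\begin{question}
Is it true that $\mathcal{E}(P,M)\lesssim(P/M)^3$ for $1\le M\le P^{1/3}$?
\end{question}

Finally, multiplicativity ensures that the same sum $h$ occurs for all the multipliers $m$ in Lemma \ref{factor}. Applications to partition regularity, such as those of \cite{CLP}, require estimates for arbitrary bounded coefficients, which our proof does not provide.

\begin{question}
Does Theorem \ref{moment}(i) hold for every bounded sequence $c$ supported on the integers without a prime factor larger than $N^\eta$?
\end{question}

\end{document}
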